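\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{convention}[thm]{}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\gr}{gr}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\cU}{\mathcal U}
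\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Pb}{\overline{\mathcal P}}
\newcommand{\Jb}{\overline{\mathcal J}}
\newcommand{\Jn}{\mathcal J^{\natural}}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\wt}{\widetilde}
\newcommand{\bk}{\mathbf k}

\title{Fourier--Mukai transforms for generalized line bundles on curves in a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Melo, Rapagnetta and Viviani proved that the integral transform from the generalized Jacobian of a reduced curve with planar singularities to any of its fine compactified Jacobians is fully faithful. In characteristic zero, we enlarge the source to the whole singular moduli space of stable generalized line bundles, for an arbitrary second polarization. At the same time we drop the assumptions that the curve is reduced and that the polarization is general: the curve can be any effective divisor on any smooth projective surface. The target is the stack of semistable sheaves with its natural derived structure. This structure is trivial for reduced curves and for the fibers of the Hitchin system.
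\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By a theorem of Mukai \cite{Muk}, the Poincar\'e bundle induces an autoequivalence of the derived category of the Jacobian of a smooth projective curve. For a singular curve $X$ the Jacobian $J(X)$ is usually not proper, and one compares it with a compactification $\overline J_X$. When $X$ has planar singularities, the transform $D(J(X))\to D(\overline J_X)$ is fully faithful. This was proved by Arinkin \cite{Ar1} for integral curves, and by Melo, Rapagnetta and Viviani \cite[Thm.~A]{MRV1} for fine compactified Jacobians of reduced curves. In characteristic zero or large, the same authors extended the transform to an equivalence between fine compactified Jacobians \cite{Ar2,MRV2}.

These results have been developed in several directions. Arinkin and Fedorov \cite{AF} treat degenerate abelian schemes with integral fibers, and Kass \cite{Kas} proves autoduality for coarse compactified Jacobians of nodal curves. Li \cite{Li} constructs Poincar\'e sheaves for twisted Higgs bundles of rank two. Toda \cite{To1,To2} proves the Dolbeault Langlands conjecture of \cite{DP,PaT}, which allows strictly semistable sheaves, over reduced spectral curves in rank two and over spectral curves with singularities of type $A$ in any rank.

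This paper proves full faithfulness for an arbitrary curve on an arbitrary smooth surface, with a source that includes sheaves which are not line bundles. Non-reduced curves matter because they occur as spectral curves. The method of \cite{Ar1,Ar2,MRV1,MRV2} relies on the equigeneric stratification of the deformation space of $X$, which is not available for them. Our proof never deforms $X$.

\subsection{Compactified Jacobians of curves on a surface}

Let $S$ be a smooth projective surface over an algebraically closed field $k$ of characteristic zero, and let $X=\sum m_iC_i$ be a non-zero effective divisor on $S$. Put $g=1-\chi(\cO_X)$. Every reduced projective curve with planar singularities arises in this way \cite{AK79}.

A pure one-dimensional sheaf $F$ on $S$ is locally the cokernel of a square matrix, whose determinant defines a divisor $\Div F$. Let $\cM_X=\coprod_\chi\cM_X^\chi$ be the derived stack of such sheaves with $\Div F=X$, decomposed by Euler characteristic (see \S\ref{S:stack}). A \emph{generalized line bundle} is a pure $\cO_X$-module that is invertible on a dense open subset of $X$. These form an open substack $\cM_X^\natural\subseteq\cM_X$. If $X$ is reduced, both are the usual stack of torsion-free sheaves of rank one.

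A \emph{polarization} is a tuple $q=(q_i)$ of rational numbers with $|q|:=\sum m_iq_i\in\mathbb Z$. For $Y=\sum n_iC_i$ put $q_Y=\sum n_iq_i$, and for a sheaf $E$ on $X$ put $\chi_q(E)=\chi(E)-q_{\Div E}$. A sheaf $F\in\cM_X^{|q|}$ is \emph{$q$-semistable} (resp.\ \emph{$q$-stable}) if $\chi_q(E)\le0$ (resp.\ $<0$) for all subsheaves $0\ne E\subsetneq F$. We write
\[
\Jb_X(q)=\{q\text{-semistable sheaves}\},\qquad
\Jn_X(q)=\{q\text{-stable generalized line bundles}\}
\]
for the corresponding open substacks of $\cM_X^{|q|}$. The second is a $\Gm$-gerbe over a quasi-projective scheme $J_X^\natural(q)$. We denote by $D(\Jn_X(q))_d$ the category of complexes on which scalars act with weight $d$. It is $D(J_X^\natural(q))$ when $d=0$ or when the gerbe is trivial, as it is for reduced $X$.

For $F\in\cM_X$ and a line bundle $G$ on $X$, the \emph{Poincar\'e line bundle} is defined as in \cite{MRV1} through the determinant of cohomology $\cD=\det R\Gamma$:
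\begin{equation}\label{E:P}
\cP_{(F,G)}=\cD(F\otimes G)^{-1}\otimes\cD(F)\otimes\cD(G).
\end{equation}

\subsection{Main results}

\begin{thmA}
Let $X$ be a non-zero effective divisor on $S$, let $q'$ be any polarization, let $\chi\in\mathbb Z$, and put $d=\chi-\chi(\cO_X)$. There is a pseudo-coherent complex $\Pb$ on $\cM_X^\chi\times\Jn_X(q')$ with the following properties.
\begin{enumerate}[(i)]
\item $\Pb$ is flat over $\cM^\chi_X$, and its fibers are maximal Cohen--Macaulay sheaves on $\Jn_X(q')$. Over the locus of line bundles in $\Jn_X(q')$ it is isomorphic to $\cP$.
\item For every polarization $q$ with $|q|=\chi$, the integral transform
\[
\Phi^{\Pb}\colon D(\Jn_X(q'))_d\longrightarrow D(\Jb_X(q)),\qquad E\longmapsto Rp_{1*}(p_2^*E\otimes^L\Pb)
\]
is fully faithful. The same is true with the whole stack $\cM_X^\chi$ as target.
\end{enumerate}
\end{thmA}

The source is non-empty for some $q'$ exactly when $X$ is \emph{numerically connected}, that is, $Y\cdot(X-Y)>0$ for all $0<Y<X$ (Remark \ref{R:conn}). For reduced curves this just means connected. In that case $J(X)$ is open in $J_X^\natural(q^{\rm can})$, where $q^{\rm can}_Y=-\frac12\deg_Y\omega_X$. Since direct image along an open embedding is fully faithful, Theorem A contains \cite[Thm.~A]{MRV1} in characteristic zero.

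For reduced $X$ the source is the entire stable locus of a compactified Jacobian, and neither polarization has to be general. For non-reduced $X$ the source may contain no line bundle at all, since a line bundle on $X=rC$ has Euler characteristic congruent to $\chi(\cO_X)$ modulo $r$.

Let $\Pb_G$ be the derived restriction of $\Pb$ to $\Jb_X(q)\times\{G\}$. The next statement extends \cite[Cor.~B]{MRV1}.

\begin{corB}
For $G,G'\in\Jn_X(q')$ we have
\[
\Ext^*_{\Jb_X(q)}(\Pb_G,\Pb_{G'})=
\begin{cases}0&\text{if }G\not\cong G',\\
\Ext^*_{J^\natural_X(q')}(\bk(G),\bk(G))&\text{if }G=G'.\end{cases}
\]
If $X$ is numerically connected and $q'=q^{\rm can}$, then $H^*(\Jb_X(q),\Pb_G)$ vanishes for $G\not\cong\cO_X$ and equals $\bigwedge^*H^1(X,\cO_X)$ for $G=\cO_X$.
\end{corB}

The source never has a derived structure, and in the main cases of interest neither does the target.

\begin{thmC}
\begin{enumerate}[(i)]
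\item $\cM_X^\natural$ is a classical stack, locally a complete intersection of pure dimension $g-1$.
\item The same holds for $\cM_X$ if $X$ is numerically connected and $K_S\cdot C_i\le0$ whenever $m_i\ge2$. In this case $\Pb$ is a maximal Cohen--Macaulay sheaf.
\end{enumerate}
\end{thmC}

Part (ii) applies to all numerically connected curves on del Pezzo, K3, Enriques and abelian surfaces, and to the spectral curves of the Hitchin system (see the Appendix). Related dimension estimates are due to Yuan \cite{Yua}.

One would also like to allow in the source the stable sheaves that are not generically invertible, such as bundles of rank two on $C$ when $X=2C$. We do not prove this. We also do not treat positive characteristic, because we apply Haiman's theorem to arbitrarily many points.

\subsection{Sketch of the proofs}

Arinkin \cite{Ar2} associates with a sheaf $E$ on $S$ an object $E^{\{n\}}$ on the Hilbert scheme $S^{[n]}$. Applied to the sheaves of the source, this gives a kernel $\cQ$ on $X^{[n]}\times\Jn_X(q')$. The proof of \textbf{Theorem A} has three steps.

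First, we bound the weights of $(F'\oplus F'')^{\{m\}}$ at a subscheme $Z'$ by the lengths of $Z'\cap\Div F'$ and $Z'\cap\Div F''$ (Lemma \ref{L:supp}). Bounds of this kind were proposed in \cite{PaT} and proved in \cite{To1,To2} for the curves considered there.

Second, we show that morphisms between complexes obeying these bounds are the same on $\cM_X^\chi$, on $\Jb_X(q)$ and on $X^{[n]}$ for $n\gg0$ (Proposition \ref{P:comp}). This is a quantization theorem in the sense of Teleman \cite{Tel} and Halpern-Leistner \cite{HL}. We prove it directly, as our stacks need not be quasi-smooth. It lets us lift $\cQ$ uniquely to a kernel on $\cM_X^\chi\times\Jn_X(q')$, without having a formula for the lift.

Third, we prove full faithfulness on $X^{[n]}$. The McKay correspondence computes morphisms on $S^{[n]}$ as symmetric powers, much as in the geometric Rankin--Selberg method \cite{Lys}. To pass from $S^{[n]}$ to $X^{[n]}$ we use the symmetry $I_{Z'}^{\{n\}}\cong I_Z^{\{m\}}$ on $S^{[n]}\times S^{[m]}$ (Proposition \ref{P:sym}). The error terms vanish by the second step.

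\subsection{Outline of the paper}

Section \ref{S:Jac} introduces the stacks and their Abel maps, and proves Theorem C. Section \ref{S:Hilb} concerns Arinkin's construction. Section \ref{S:res} contains the quantization theorem, and Section \ref{S:Poin} constructs $\Pb$. Theorem A and Corollary B are proved in Section \ref{S:proof}. The Appendix specializes the results to Hitchin fibers.

\subsection*{Notations}

\begin{convention}
A \textbf{subcurve} of $X$ is a divisor $0\le Y\le X$, and it is \emph{non-trivial} if $Y\ne0,X$. We put $Y^c=X-Y$ and $\delta_Y=Y\cdot Y^c$. For a line bundle $M$ on $X$ we have
\begin{equation}\label{E:add}
\chi(M|_Y)+\chi(M|_{Y^c})=\chi(M)+\delta_Y .
\end{equation}
We write $\ell(E)$ for the sum of the multiplicities of $\Div E$. If $\Div F'=Y$ and $\Div F''=Y^c$, then $\chi(\RHom_S(F',F''))=-\delta_Y$ by Riemann--Roch.
\end{convention}

\begin{convention}
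$D(-)$ is the unbounded \textbf{derived category} of quasi-coherent sheaves, as a stable $\infty$-category. A subcategory is \emph{localizing} if it is closed under shifts, cones and direct sums. Functors applied to complexes are derived.
\end{convention}

\begin{convention}
$X^{[n]}\subset S^{[n]}$ are the \textbf{Hilbert schemes} of $n$ points. We write $I_Z\subset\cO_S$ and $I_{Z/X}\subset\cO_X$ for the ideals of $Z$, and $|Z|$ for its length. The \emph{points} of $Z$ are counted with multiplicity.
\end{convention}

\section{Compactified Jacobians}\label{S:Jac}

This section sets up the moduli stacks and relates them to the Hilbert schemes of $X$.

\subsection{The stack of sheaves}\label{S:stack}

Let $\mathfrak P$ be the stack of perfect complexes of rank zero and Tor-amplitude $[-1,0]$. It is a higher Artin stack, and the spaces of square matrices form a smooth atlas \cite{TV}. Their determinants glue to an effective Cartier divisor $\mathfrak D\subset\mathfrak P$ \cite{KM}, that is, to a morphism $\mathfrak P\to[\mathbb A^1/\Gm]$. The universal complex is the direct image of a coherent sheaf on $\mathfrak D$. We define $\cM_X$ as the derived fiber over $X$ of
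\[
\Map(S,\mathfrak P)\longrightarrow\Map(S,[\mathbb A^1/\Gm]).
\]
The following properties are standard consequences of this definition.

\begin{fact}\label{F:stack}
\begin{enumerate}[(i)]
\item $\cM_X$ is a derived Artin stack, locally of finite presentation. Its truncation parametrizes the flat families of pure sheaves on $S\times T$ with divisor $X\times T$, and it has affine diagonal.
\item The universal perfect complex $\cF$ on $S\times\cM_X$ is the direct image of a flat family on $X\times\cM_X$. In particular \eqref{E:P} makes sense on $\cM_X$.
\item The tangent complex at $F$ fits in an $\operatorname{Aut}(F)$-equivariant triangle
\[
\mathbb T_F\to\RHom_S(F,F)[1]\to R\Gamma(\cO_X(X)),
\]
with trivial action on the last term. The second map is induced by the differential of the determinant, $\tau_F\colon\mathcal Ext^1_S(F,F)\to\cO_X(X)$.
\item Up to tensoring by a line bundle, $q$-semistability is Simpson's semistability for a suitable ample line bundle on $X$. Hence $\Jb_X(q)$ is of finite type, and the truncation of its stable locus is a $\Gm$-gerbe over a quasi-projective scheme \cite{Sim}.
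\end{enumerate}
\end{fact}

By (iii), $\mathbb T_F$ has Euler characteristic $g-1$ and lives in degrees $[-1,2]$. The group $H^2(\mathbb T_F)=H^1(\operatorname{coker}\tau_F)$ carries the trivial action of $\operatorname{Aut}(F)$. If $F$ is locally the cokernel of an $r\times r$ matrix, the image of $\tau_F$ is generated by its minors of size $r-1$. So $H^2(\mathbb T_F)=0$ when $F$ is a generalized line bundle, and $\cM_X^\natural$ is quasi-smooth.

Recall that a quasi-smooth stack whose truncation has dimension at most the virtual dimension is classical and locally a complete intersection. Recall also that the sheaves of $\cM_X^\chi$ whose subsheaves have Euler characteristic at most a given constant form a bounded family \cite[Thm.~3.3.7]{HuL}.

\subsection{Abel maps}

\begin{lemma}\label{L:dim}
Let $Y\subset S$ be a curve and $1\le j\le n$.
\begin{enumerate}[(i)]
\item The locus of $Z\in S^{[n]}$ with at least $j$ points on $Y$ has codimension $j$. Outside a subset of larger codimension, $Z$ has exactly $j$ points on $Y$, they are smooth points of $Y_{\rm red}$, and at each of them $Z$ lies on a smooth curve transversal to $Y_{\rm red}$.
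\item The locus of $Z$ with at least $j$ points in a given finite set has codimension at least $j+1$.
\item $X^{[n]}$ is locally a complete intersection of pure dimension $n$, and its generic points avoid any given finite subset of $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \cite{Bri}, the subschemes of length $a$ supported at a given point form an irreducible variety of dimension $a-1$, whose general member is curvilinear. Such a subscheme therefore contributes $a+1\le 2a$ parameters if its support moves in $S$, $a$ parameters if it moves in $Y$, and $a-1$ if it is fixed. This gives (i) and (ii). Part (iii) follows, because $X^{[n]}$ is the zero locus of a section of a vector bundle of rank $n$ on $S^{[n]}$.
\end{proof}

Let $L$ be a line bundle on $S$; we use the same letter for $L|_X$. For an $\cO_X$-module $E$, Serre duality gives $\RHom_X(E,L)=R\Gamma(E\otimes L^{-1}\otimes\omega_X)^\vee[-1]$. We denote the Euler characteristic of this complex by $h(E)$. Let
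\[
\cV=\Spec_{\cM_X^\chi}\Sym\big(R\Gamma(\cF\otimes L^{-1}\otimes\omega_X)[1]\big)
\]
be the derived stack of pairs $(F,\phi\colon F\to L|_X)$. It is affine and quasi-smooth over $\cM_X^\chi$, with relative tangent complex $\RHom_X(F,L)$. Over the locus where $H^0(F\otimes L^{-1}\otimes\omega_X)=0$ it is a vector bundle, whose fiber coordinates have weight $1$ for the scalar automorphisms of $F$.

The next lemma is dual to the description of Hilbert schemes by stable pairs in \cite{PT}.

\begin{lemma}\label{L:abel}
The open substack of $\cV$ where $\phi$ is injective is the classical scheme $X^{[n]}$, with $n=\chi(L|_X)-\chi$.
\end{lemma}
\begin{proof}
A flat family of injections $F\to L|_X$ has a finite flat cokernel, so it is a family $I_{Z/X}\otimes L$. Conversely, the divisor of such a family over $T$ agrees with $X\times T$ away from $Z$, which has codimension two in each fiber, and hence everywhere. So the truncation is $X^{[n]}$. The substack is quasi-smooth of virtual dimension $g-1+h(F)=n$, so it is classical by Lemma \ref{L:dim}(iii).
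\end{proof}

We call $A_L\colon X^{[n]}\to\cM_X^\chi$, $Z\mapsto I_{Z/X}\otimes L$, the \emph{Abel map}.

\subsection{Proof of Theorem C}

A given generalized line bundle $F$ embeds in $L|_X$ and satisfies $H^0(F\otimes L^{-1}\otimes\omega_X)=0$ once $L$ is ample enough. So the Abel maps provide smooth charts for $\cM_X^\natural$, which proves (i). For (ii) we prove two claims.

\smallskip
\noindent\underline{Claim 1:} $\cM_X$ is quasi-smooth.

At the generic point of $C_i$ we can write $F\cong\bigoplus\cO/(t^{a_j})$ with $\sum a_j=m_i$, and $\operatorname{coker}\tau_F$ has length $m_i-\max a_j$ there. Modulo a sheaf of finite length, this cokernel is therefore $\cO_Y(X)$, for a subcurve $Y\neq X$ supported on the multiple components. So $H^2(\mathbb T_F)$ is dual to $H^0(K_S(Y-X)|_Y)$. A non-zero section would generate a subsheaf $\cO_{Y'}\subseteq K_S(Y'-X)|_{Y'}$ with $0<Y'\le Y$. This gives $K_S\cdot Y'\ge\delta_{Y'}>0$, a contradiction.

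\smallskip
\noindent\underline{Claim 2:} The truncation of $\cM_X$ has dimension at most $-\chi(\cO_X)$.

We use only the hypothesis on $K_S$, which passes to subcurves, and argue by induction on $X$. Choose an effective divisor $B$ on the smooth locus of $X$ such that $N=K_S|_X(-B)$ has degree $\le0$ on every component. Let $\cU$ be a quasi-compact open substack of $\cM_X^\chi$. Choose $L$ so that every $F\in\cU$ has $h(F)>0$ and $\Ext^1_X(F,L)=\Ext^1_X(F,L\otimes N)=0$. The pairs $(F,\phi)$ with $F\in\cU$ and $\phi\ne0$ then form a stack of dimension $\dim\cU+h(F)$.

Put $F'=\ker\phi$, $F''=\operatorname{im}\phi$ and $Y=\Div F''$, and count parameters.
\begin{itemize}
\item $F''$ is a subsheaf of $L(-Y^c)|_Y$ of colength $h(F'')-\chi(\cO_Y)$. By Lemma \ref{L:dim}(iii) it depends on that many parameters.
\item $F'$ moves in a stack of dimension at most $-\chi(\cO_{Y^c})$, by induction.
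\item The extensions of $F''$ by $F'$ on $S$ form a stack of dimension $\delta_Y+\dim\Hom(F',F''\otimes K_S)$.
\end{itemize}
Near each point of $B$, one of $F',F''$ vanishes. Hence $\Hom(F',F''\otimes K_S)$ embeds in $\Hom(F',L\otimes N)$, which has dimension $h(F')+\deg_{Y^c}N\le h(F')$. By \eqref{E:add}, the total is at most $h(F)-\chi(\cO_X)$, as claimed.

\smallskip
The two claims prove the first assertion of (ii). The second then follows from Theorem A(i), whose proof does not use (ii). \qed

\section{Sheaves on Hilbert schemes}\label{S:Hilb}

We recall Arinkin's construction, and then establish the two properties of it on which the proof rests: a bound on supports and a symmetry.

Let $\wt S^{[n]}$ be the reduced fiber product of $S^{[n]}$ and $S^n$ over $\Sym^nS$, with projections $\psi$ to $S^{[n]}$ and $\sigma$ to $S^n$. For a sheaf $E$ on $S$, let $E^{[n]}$ be the (underived) tautological sheaf, with fiber $H^0(E\otimes\cO_Z)$ at $Z$.

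\begin{fact}[Haiman \cite{Hai}, Bridgeland--King--Reid \cite{BKR}]\label{F:BKR}
The scheme $\wt S^{[n]}$ is Cohen--Macaulay, and $\psi$ is finite and flat of degree $n!$. The functor
\[
\Xi\colon D([S^n/\mathfrak S_n])\to D(S^{[n]}),\qquad N\mapsto(\psi_*\sigma^*N)^{\rm sign}\otimes(\det\cO^{[n]})^{-1}
\]
is an equivalence (see \cite{Kru} for this direction of the functor).
\end{fact}

For perfect complexes $E,E_1,\dots,E_s$ on $S$ and $j_1+\dots+j_s=n$, put
\[
E^{\{n\}}=\Xi(E^{\boxtimes n}),\qquad
\langle E_1^{j_1},\dots,E_s^{j_s}\rangle=\Xi\big(\operatorname{Ind}(E_1^{\boxtimes j_1}\boxtimes\dots\boxtimes E_s^{\boxtimes j_s})\big),
\]
where we induce from $\prod\mathfrak S_{j_i}$ to $\mathfrak S_n$. These are perfect complexes. They are defined in the same way for families over any derived stack, compatibly with base change. We use three of their properties, all valid in families.

First, Fact \ref{F:BKR} and the K\"unneth formula give
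\begin{equation}\label{E:RS}
\RHom_{S^{[n]}}(E_1^{\{n\}},E_2^{\{n\}})=\Sym^n\RHom_S(E_1,E_2).
\end{equation}

Second, an exact sequence $0\to E_1\to E\to E_2\to0$ induces a finite filtration of $E^{\{n\}}$ with graded pieces $\langle E_2^j,E_1^{n-j}\rangle$. The last quotient is $E_2^{\{n\}}$, and the filtration splits if the sequence does.

Third, $\wt S^{[n]}$ is closed in the $n$-th fiber power of the universal subscheme. For a sheaf $E$ this gives a natural surjection
\begin{equation}\label{E:wedge}
\textstyle\bigwedge^nE^{[n]}\otimes(\det\cO^{[n]})^{-1}\twoheadrightarrow\mathcal H^0(E^{\{n\}}).
\end{equation}
For $E=\cO_S$ it is a surjection of line bundles, so $\cO_S^{\{n\}}=\cO$. Applying this to the presentation $\cO(-X)\to\cO_S$ of $\cO_X$, we find that $\mathcal H^0(\cO_X^{\{n\}})$ is the quotient of $\cO$ by the matrix entries of $\cO(-X)^{[n]}\to\cO^{[n]}$. That is,
\begin{equation}\label{E:OX}
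\mathcal H^0(\cO_X^{\{n\}})=\cO_{X^{[n]}} .
\end{equation}

Part (i) of the next lemma, and Lemma \ref{L:Q}, follow the arguments of \cite{Ar2}.

\begin{lemma}\label{L:supp}
Let $E$ be a pure sheaf with $\Div E=Y$.
\begin{enumerate}[(i)]
\item $E^{\{n\}}$ is a Cohen--Macaulay sheaf of codimension $n$.
\item For all perfect complexes $E_2,\dots,E_s$, the complex $\langle E^j,E_2^{j_2},\dots,E_s^{j_s}\rangle$ is supported on the closed set $\{Z:|Z\cap Y|\ge j\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The object $\sigma^*(E^{\boxtimes j}\boxtimes\cO)$ is a complex of vector bundles in degrees $[-j,0]$ on a Cohen--Macaulay scheme. Its support has codimension $j$, by Lemma \ref{L:dim}(i). By the acyclicity lemma of Peskine and Szpiro it is a Cohen--Macaulay sheaf of codimension $j$. Hence so is the $\mathfrak S_j$-anti-invariant part $\mathcal C$ of its direct image under $\psi$. The case $j=n$ is (i).

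For (ii), resolve $E_2^{\boxtimes j_2}\boxtimes\dots\boxtimes E_s^{\boxtimes j_s}$ locally by free modules. These involve only the last $n-j$ coordinates, on which $\mathfrak S_j$ acts trivially. So our complex is locally a direct summand of a complex whose terms are sums of copies of $\mathcal C$, and it suffices to bound the support of $\mathcal C$.

This support has pure codimension $j$. A general point $Z$ of any of its components is therefore as described in Lemma \ref{L:dim}(i). For $p\in Y$, let $Z_p$ be the part of $Z$ at $p$ and let $a_p$ be its length, so that $\sum a_p=j$. As in \eqref{E:wedge}, the fiber of $\mathcal C$ at $Z$ is a quotient of a sum of copies of $\bigotimes_p\bigwedge^{a_p}(E\otimes\cO_{Z_p})$. Hence $a_p\le\dim E\otimes\cO_{Z_p}$ for all $p$.

Now $Z_p$ lies on a smooth curve $\Delta$ transversal to $Y_{\rm red}$, and the length of $E\otimes\cO_\Delta$ at $p$ is the intersection number $(\Delta\cdot Y)_p$. So $a_p\le(\Delta\cdot Y)_p$, which means $Z_p\subset Y$. Thus $|Z\cap Y|\ge j$. By semicontinuity this holds on the whole support.
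\end{proof}

\begin{lemma}\label{L:Q}
Let $\cG$ be a flat family of generalized line bundles over a classical stack $T$ of finite type. Then $\cG^{\{n\}}$ is the direct image of a $T$-flat sheaf $\cQ_n(\cG)$ on $X^{[n]}\times T$ with maximal Cohen--Macaulay fibers. Where $\cG$ is invertible along $Z$, it is the line bundle $\Nm_Z(\cG)=\det H^0(\cG|_Z)\otimes\det H^0(\cO_Z)^{-1}$.
\end{lemma}
\begin{proof}
By Lemma \ref{L:supp}(i), $\cG^{\{n\}}$ is a $T$-flat sheaf with Cohen--Macaulay fibers of dimension $n$. Where $\cG$ is invertible along $Z$, the assertions follow from \eqref{E:wedge} and \eqref{E:OX}. By the dimension count of Lemma \ref{L:dim}, this open set contains the associated points of every fiber, and hence those of $\cG^{\{n\}}$. So the ideal of $X^{[n]}$ annihilates $\cG^{\{n\}}$.
\end{proof}

\begin{prop}\label{P:sym}
Let $Z$ and $Z'$ be the universal subschemes over $S^{[n]}\times S^{[m]}$.
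\begin{enumerate}[(i)]
\item On $S^{[n]}\times S^{[m]}$ we have $I_{Z'}^{\{n\}}\cong I_Z^{\{m\}}$.
\item On $X^{[n]}\times X^{[m]}$ we have $\cQ_n(I_{Z'/X})\cong\cQ_m(I_{Z/X})$.
\end{enumerate}
\end{prop}
\begin{proof}
(i) Let $C$ be the cone of $I_{Z'}^{\{n\}}\to\cO_S^{\{n\}}=\cO$. It vanishes where $Z\cap Z'=\emptyset$. Consider a point of the scheme $S^{[n]}\times S^{[m]}$ at which exactly $j\ge1$ points of $Z$ lie in the support of $Z'$. Since $I_{Z'}$ has projective dimension one, $C$ is locally a complex of free modules in degrees $[-j-1,0]$. The local ring has depth at least $j+1$, by Lemma \ref{L:dim}(ii). The acyclicity lemma now shows that $C$ is a sheaf, so $I_{Z'}^{\{n\}}$ is an ideal sheaf.

By \eqref{E:wedge}, this ideal is generated by the $n\times n$ minors of $I_{Z'}^{[n]}\to\cO^{[n]}$. It is therefore the zeroth Fitting ideal of the direct image of $\cO_{Z\cap Z'}$, which is symmetric in $Z$ and $Z'$.

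(ii) The map $\cQ_n(I_{Z'/X})\to\cQ_n(\cO_X)=\cO$ is an isomorphism where $Z\cap Z'=\emptyset$. This open set contains the associated points of the source, by Lemmas \ref{L:Q} and \ref{L:dim}(iii). So the map is injective, and its image is again the Fitting ideal of $\cO_{Z\cap Z'}$.
\end{proof}

\section{Restriction to compactified Jacobians and Hilbert schemes}\label{S:res}

In this section we compare morphisms on $\cM_X^\chi$, on $\Jb_X(q)$ and on $X^{[n]}$. Fix $\chi$, an integer $m\ge1$, and rational numbers $b_Y$, indexed by the non-trivial subcurves, such that
\begin{equation}\label{E:b}
b_Y+b_{Y^c}=m+\delta_Y .
\end{equation}

\begin{defi}\label{D:adm}
Let $U$ be an affine scheme of finite type and let $0\le j\le m$. A perfect complex on $\cM_X^\chi\times U$ is \emph{admissible of degree $j$} if the following holds at every $k$-point $(F'\oplus F'',u)$, where one summand may be zero. The torus $\Gm^2$ that scales $F'$ and $F''$ acts on the cohomology of the fiber through characters $(j',j'')$ such that
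\[
j',j''\ge0,\qquad j'+j''=j,
\]
and such that, if $Y=\Div F'$ is non-trivial,
\[
j'<b_Y,\qquad j''<b_{Y^c}.
\]
We let $\cW_j\subset D(\cM_X^\chi)$ be the localizing subcategory generated by the direct images of all such complexes. Scalars act on $\cW_j$ with weight $j$.
\end{defi}

\begin{prop}\label{P:comp}
For every polarization $q$ with $|q|=\chi$ and every sufficiently ample $L$, the maps
\[
\RHom_{\Jb_X(q)}(\cA,\cB)\longleftarrow\RHom_{\cM_X^\chi}(\cA,\cB)\longrightarrow\RHom_{X^{[n]}}(A_L^*\cA,A_L^*\cB)
\]
are isomorphisms for all $0\le j\le m$, $\cA\in\cW_j$ and $\cB\in\cW_m$. In particular all three terms vanish if $j<m$.
\end{prop}

The proof occupies the rest of the section.

\subsection{Three stratifications}

Fix an integer $c$ larger than $m+|\delta_Y|+|\chi(\cO_Y)|$ for every subcurve $Y$. Take $L$ so ample that $r_i:=\deg_{C_i}(L\otimes\omega_X^{-1})-c>q_i$ for all $i$. Then $\chi_r(E)=c\,\ell(E)-h(E)$.

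Call a pure $\cO_X$-module \emph{negative} if $\chi_r(E)\le0$ for all its subsheaves $E$. Negative sheaves are closed under subsheaves and extensions, and $q$-semistable sheaves are negative. A negative $F$ has $H^0(F\otimes L^{-1}\otimes\omega_X)=0$. Indeed, a non-zero section would generate some $\cO_Y$, and so give a subsheaf $E\subset F$ with $h(E)=-\chi(\cO_Y)<c$.

Let $\cM^-\subset\cM_X^\chi$ be the locus of negative sheaves. Let $\cM_{\le N}$ be the locus where $\chi_q\le N$ on all subsheaves, for $N\ge0$. Let $\cV^-\subset\cV$ be the locus where $\ker\phi$ is negative. In each case the Euler characteristics of the subsheaves of $F$ are bounded above, so these loci are of finite type. They are open: on a bounded family, the offending subsheaves have finitely many Hilbert polynomials and are parametrized by a proper Quot scheme. We obtain a diagram
\[
\Jb_X(q)\subseteq\cM^-\xleftarrow{\ v\ }\cV|_{\cM^-}\subseteq\cV^-\supseteq X^{[n]},
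\]
in which $v$ is a vector bundle.

For $s=q$ or $r$, the subsheaves of $F$ that maximize $\chi_s$ are saturated, and they are closed under sums and intersections. Let $F_{>s}$ be the smallest one. Its non-zero quotients have $\chi_s>0$, while the subsheaves of $F/F_{>s}$ have $\chi_s\le0$.

We treat three situations together. In each we specify a stack $\cU$, a subsheaf $F'\subseteq F$ with quotient $F''$, and a cocharacter $\lambda$ of $\operatorname{Aut}(F'\oplus F'')$.
\[
\begin{array}{c|c|c|c|c|c}
&\cU&F'&\text{locus }F'=0&\lambda(t)&\text{value of }E\subseteq F\\ \hline
\rm(I)&\cM^-\text{ or }\cM_{\le N}&F_{>q}&\Jb_X(q)&(1,t^{-1})&(\chi_q(E),-\ell(E))\\
\rm(II)&\cV^-&F_{>r}&\cV|_{\cM^-}&(1,t^{-1})&(\chi_r(E),-\ell(E))\\
\rm(III)&\cV^-&\ker\phi&X^{[n]}&(t,1)&(\ell(E),\chi(E))
\end{array}
\]
In (III), ``subsheaf'' will always mean a subsheaf killed by $\phi$. With this convention, $F'$ is in each case the unique subsheaf of maximal value for the lexicographic order. The \emph{type} of a subsheaf $E$ is $(\Div E,\chi(E))$, and the type of an object of $\cU$ is that of its $F'$.

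The \emph{graded object} $\gr$ of an object of $\cU$ is $F'\oplus F''$. It is equipped with the map $(\phi|_{F'},0)$ in (II), and with $(0,F''\hookrightarrow L|_X)$ in (III), so it is fixed by $\lambda$. It again lies in $\cU$, with canonical subsheaf $F'$. This follows from the properties of $F_{>s}$ and of negative sheaves just listed; note that $F''$ is negative in (I) and (II).

Only finitely many types occur in $\cU$. Let $\tau$ be one of maximal value, and assume that $F'\ne0$ for this type. Any subsheaf of type $\tau$ of any object of $\cU$ is then the canonical subsheaf $F'$. So the relative Quot scheme of subsheaves of type $\tau$ is proper and injective over the truncation of $\cU$. It is also unramified. In (I) and (II) this is because $\Hom(F',F'')=0$. In (III), a tangent vector is a map $F'\to F''$ that vanishes after composition with the injection $F''\to L|_X$.

The objects of type $\tau$ therefore form a closed substack $\cS\subset\cU$, stable under $\gr$. Replacing $\cU$ by $\cU\setminus\cS$ and repeating, we reach the locus $F'=0$ in finitely many steps. From now on $\cS\subset\cU$ denotes one of these steps, and $Y=\Div F'$. In (I) and (II) the subcurve $Y$ is non-trivial, because $\chi_s(F)\le0<\chi_s(F')$.

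Consider the tangent complex of $\cU$ at a graded object of $\cS$. By Fact \ref{F:stack}(iii), $\lambda$ acts on it with weights $-1,0,1$, and acts trivially on its $H^2$. The part of weight $-1$ is $\RHom_S(F',F'')[1]$, extended in (III) by $\RHom_X(F',L)$. Its Euler characteristic is
\begin{equation}\label{E:eta}
\eta=\delta_Y\ \text{ in (I) and (II)},\qquad \eta=\delta_Y+h(F')>m\ \text{ in (III)}.
\end{equation}
The last inequality holds because $F'$ is negative and non-zero, so that $h(F')\ge c$.

\subsection{Local cohomology along a stratum}

We compute on affine covers with a $\Gm$-action, as in \cite{HL,AHLH}.

\begin{defi}
A \emph{chart} is a derived affine scheme $W=\Spec A$ of finite presentation with a $\Gm$-action, together with a smooth morphism $[W/\Gm]\to\cU$, such that:
\begin{enumerate}[(a)]
\item every fixed point maps to a graded object of $\cS$, with $\Gm$ acting through $\lambda$;
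\item every point $x$ over $\cS$ has a limit $\lim_{t\to0}tx$ in $W$.
\end{enumerate}
\end{defi}

If $x$ has a limit, the Rees construction applied to its orbit closure produces a subsheaf of type $\tau$, by (a). So $x$ lies over $\cS$, and the degeneration is the one defined by $F'\subset F$. Hence the preimage of $\cS$ is the zero set of the ideal $I$ generated by the functions of positive weight.

\begin{lemma}\label{L:chart}
There is a chart $W$ whose image contains $\cS$ and on which $\Gm$ acts freely outside the fixed locus. The fiber products $W\times_\cU\dots\times_\cU W$, with the diagonal action, are also charts.
\end{lemma}
\begin{proof}
Choose $\nu$ such that $F(\nu)$ is globally generated and has no $H^1$, for all $F$ in $\cU$. Over $\cS$ the same then holds for $F'$ and $F''$. Write $\cU=[\Sigma/\mathrm{GL}(V)]$, where $\Sigma$ is the derived scheme of framings $H^0(F(\nu))\cong V$. Its truncation is affine over a locally closed subscheme of a Quot scheme. So $\Sigma$ is covered by affine open sets invariant under any given cocharacter of $\mathrm{GL}(V)$.

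Fix a decomposition $V=V'\oplus V''$ with $\dim V'=h^0(F'(\nu))$, and let $\lambda$ act on it as in the table. If a point of $\Sigma$ is fixed by $\lambda(t)$ for some $t\ne1$, then $F$ splits into two eigensheaves, and the point is fixed by all of $\Gm$.

Let $\cS_\Sigma\subset\Sigma$ be the preimage of $\cS$. It maps equivariantly to a Grassmannian of $V$ by $H^0(F'(\nu))$. Let $\cS'$ be the fiber over $V'$. Each point of $\cS'$ has a limit in $\Sigma$, namely its framed graded object \cite[Lemma 4.4.3]{HuL}, and this limit depends algebraically on the point.

Let $z\in\cS'$ be a fixed point. Take an invariant affine neighborhood $\Sigma_0$ of $z$ such that $\Sigma_0\cap\cS_\Sigma$ maps into the big cell $\Hom(V',V'')$. Lifting homogeneous functions, extend this map to an equivariant map $\gamma\colon\Sigma_0\to\Hom(V',V'')$. Let $W$ be the derived zero locus of $\gamma$. Its points over $\cS$ lie in $\cS'$. The map $u\mapsto\gamma(uz)$ is a submersion at $1\in\mathrm{GL}(V)$, so $W\to\cU$ is smooth at $z$.

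The following subsets of $W$ are closed and invariant, and do not contain $z$:
\begin{itemize}
\item the locus where $W\to\cU$ is not smooth;
\item the components of the fixed locus on which the eigensheaf corresponding to $V'$ is not of type $\tau$;
\item the points of $W\cap\cS'$ whose limit is not in $\Sigma_0$.
\end{itemize}
Invert an invariant function that vanishes on them but not at $z$. The result is a chart. The images of these charts are open and contain every graded object of $\cS$, so they cover $\cS$. A finite disjoint union of them is the required $W$.

The fiber products are affine, because $\cU$ has affine diagonal, and they clearly satisfy (a). They satisfy (b) because an isomorphism between objects of $\cS$ preserves $F'$, and so extends to the Rees degenerations.
\end{proof}

\begin{lemma}\label{L:loc}
For every chart, $R\Gamma_I(A)$ has weights $\le-\eta$.
\end{lemma}
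\begin{proof}
Choose a map $R\to A$ from a graded polynomial ring which is surjective on $\pi_0$. Let $\rho$ be the sum of the weights of the variables of positive weight. The local cohomology of $R$ with respect to these variables has weights $\le-\rho$.

Every point of the zero set of $I$ has a limit. So it suffices to work after localizing at the maximal ideal of the invariant ring $R_0$ defined by a fixed point $z$.

The fiber of the cotangent complex $\mathbb L_{A/R}$ at $z$ is $E_1[1]\oplus E_2[2]$, for graded vector spaces $E_1$ and $E_2$. Here $E_2$ is dual to the $H^2$ of the tangent complex of $\cU$, so it has weight zero. Let $e$ be the sum of the positive weights of $E_1$. Then $\rho-e$ is the alternating sum of the positive weights of $\mathbb L_W|_z$. To this sum $\mathbb L_\cU$ contributes $\eta$, and the vector bundle $\Omega_{W/\cU}$ contributes a non-negative amount. So $\rho-e\ge\eta$.

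By Quillen's spectral sequence \cite{Qui}, the homotopy of $A\otimes_R\bk(z)$ is a subquotient of $\bigwedge^*E_1\otimes\Sym^*E_2$, so it has weights $\le e$. Thus the minimal graded free resolution of $A$ over the localized ring $R$ has generators of weight $\le e$. Local cohomology commutes with colimits, so $R\Gamma_I(A)$ has weights $\le e-\rho\le-\eta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:comp}]
We denote pull-backs of $\cA$ and $\cB$ by the same letters.

\smallskip
\noindent\underline{Claim:} At each step, $\RHom_\cU(\cA,R\Gamma_\cS\cB)=0$.

Let $A\langle w\rangle$ be the free graded module with a generator of weight $w$. Put
\[
\begin{array}{lll}
\Omega=\{w>-b_{Y^c}\},&\Omega'=\{w<b_Y-m\}&\text{in (I) and (II)},\\
\Omega=\{w\ge0\},&\Omega'=\{w\le m\}&\text{in (III)}.
\end{array}
\]
A character $(j',j'')$ has $\lambda$-weight $-j''$ in (I) and (II), and $j'$ in (III). So at graded objects of $\cS$, every admissible complex has $\lambda$-weights in $\Omega$, and those of degree $m$ also have $\lambda$-weights in $\Omega'$. By \eqref{E:b} and \eqref{E:eta}, we have $w-w'>-\eta$ for all $w\in\Omega$ and $w'\in\Omega'$.

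Let $W=\Spec A$ be as in Lemma \ref{L:chart}. We show that $\cA|_W$ lies in the localizing subcategory generated by the $A\langle w\rangle$ with $w\in\Omega$. We may assume that $\cA$ is the direct image of an admissible complex $\cT$ on $\cM_X^\chi\times U$. A closed orbit in $W\times U$ is either a fixed point or a free orbit. Near a fixed point, graded Nakayama shows that $\cT$ is built from finitely many free modules with generators of weight in $\Omega$. Near a free orbit there is a unit of weight one, so a free module of any single weight generates all graded modules. In both cases ``near'' means after inverting an invariant function. Localizations are filtered colimits, so a finite \v Cech resolution proves the assertion. The same argument applies to $\cB$ and $\Omega'$.

These two properties persist after pull-back to any term $W_p=\Spec A_p$ of the \v Cech nerve of $W\to\cU$. By Lemma \ref{L:loc}, the equivariant morphisms
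\[
\RHom\big(A_p\langle w\rangle,R\Gamma_I(A_p\langle w'\rangle)\big)=R\Gamma_I(A_p)_{w-w'}
\]
vanish for $w\in\Omega$ and $w'\in\Omega'$. Since $A_p\langle w\rangle$ is compact and $R\Gamma_I$ commutes with colimits, $\RHom(\cA,R\Gamma_\cS\cB)$ vanishes on every $[W_p/\Gm]$.

These stacks form the \v Cech nerve of a smooth cover of $\cU'\times B\Gm$, where $\cU'$ is an open neighborhood of $\cS$. Pull-back from $\cU'$ to $\cU'\times B\Gm$ is fully faithful, so the Claim follows by descent.

\smallskip
By the Claim, in each of (I), (II), (III), restriction to the locus $F'=0$ does not change $\RHom(\cA,\cB)$. Apply (I) to $\cM_{\le N}$ and pass to the limit over $N$. This gives the first isomorphism of the proposition. Applying (I) to $\cM^-$ as well, we see that restriction from $\cM_X^\chi$ to $\cM^-$ is an isomorphism on $\RHom(\cA,\cB)$.

Next, $v_*\cO$ is the sum of $\cO$ and of bundles of positive scalar weight. Since $j\le m$, we get
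\[
\RHom(v^*\cA,v^*\cB)=\RHom_{\cM^-}(\cA,\cB\otimes v_*\cO)=\RHom_{\cM^-}(\cA,\cB).
\]
Finally, (II) and (III) identify the left side with the morphisms on $\cV^-$, and then with those on $X^{[n]}$. All these maps are compatible with pull-back from $\cM_X^\chi$.
\end{proof}

\section{The Poincar\'e sheaf}\label{S:Poin}

We now construct $\Pb$ and prove Theorem A(i). Write $\Jn=\Jn_X(q')$, which we may assume to be non-empty, and let $\cG$ be its universal sheaf.

Since $\Jn$ is of finite type, there is a line bundle $L'$ on $S$ such that every $G\in\Jn$ embeds in $L'|_X$ with colength $m\ge1$ and satisfies $\Ext^1_X(G,L')=0$. Put
\[
b_Y=\chi(L'|_Y)-q'_Y,\qquad
S_b^{[m]}=\{Z'\in S^{[m]}:|Z'\cap Y|<b_Y\text{ for all non-trivial }Y\}.
\]
The numbers $b_Y$ satisfy \eqref{E:b}, by \eqref{E:add}, and $S^{[m]}_b$ is open.

The pure quotients of $I_{Z'/X}\otimes L'$ are its images in the sheaves $L'|_Y$, and these have Euler characteristic $\chi(L'|_Y)-|Z'\cap Y|$. Hence $I_{Z'/X}\otimes L'$ is $q'$-stable exactly when $Z'\in S^{[m]}_b$. So the Abel map gives a smooth surjection
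\[
A_{L'}\colon X^{[m]}\cap S_b^{[m]}\to\Jn .
\]

\begin{remark}\label{R:conn}
For $Z'\subset X$, the product of local equations of $Y$ and $Y^c$ vanishes on $\cO_{Z'}$. So $|Z'\cap Y|+|Z'\cap Y^c|\ge m$. If $\Jn\ne\emptyset$, then \eqref{E:b} forces $\delta_Y>0$ for all non-trivial $Y$. Conversely, $\chi(\cO_Y)=q_Y^{\rm can}+\delta_Y/2$, so $\cO_X$ is $q^{\rm can}$-stable when $X$ is numerically connected.
\end{remark}

Choose $L$ as in Proposition \ref{P:comp}, and so ample that $n\ge g+m$. Put
\[
\wt\cF=\cF\otimes L^{-1},\qquad\wt\cG=\cG\otimes L'^{-1},\qquad\cQ=\cQ_n(\wt\cG)\ \text{ on }X^{[n]}\times\Jn .
\]
On $\cM_X^\chi\times S^{[m]}$, consider the perfect complexes
\[
\cT_j=\langle\wt\cF^{\,j},\cO(-X)^{m-j}\rangle\quad(0\le j\le m),\qquad\text{so that }\cT_m=\wt\cF^{\{m\}}.
\]

\begin{lemma}\label{L:T}
The pull-back of $\cT_j$ to any affine scheme of finite type over $S_b^{[m]}$ is admissible of degree $j$.
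\end{lemma}
\begin{proof}
At $F'\oplus F''$, the summand of $\cT_j$ with character $(j',j'')$ is
\[
\langle(F'\otimes L^{-1})^{j'},(F''\otimes L^{-1})^{j''},\cO(-X)^{m-j}\rangle,\qquad j'+j''=j.
\]
Suppose that it is non-zero at some $Z'\in S_b^{[m]}$ and that $Y=\Div F'$ is non-trivial. Then Lemma \ref{L:supp}(ii) gives $j'\le|Z'\cap Y|<b_Y$ and $j''\le|Z'\cap Y^c|<b_{Y^c}$.
\end{proof}

Let $U$ be the disjoint union of a finite affine open cover of $S_b^{[m]}$, and let $\iota\colon T\hookrightarrow U$ be the preimage of $X^{[m]}$. The Abel map $f\colon T\to\Jn$ is smooth, affine and surjective. Since $A_L^*\wt\cF=I_{Z/X}$, Proposition \ref{P:sym}(ii) gives
\begin{equation}\label{E:QT}
f^*\cQ\cong\cQ_m(I_{Z/X})|_T,\qquad\text{and so}\qquad\iota_*f^*\cQ\cong A_L^*\cT_m|_U .
\end{equation}
In particular $\cQ$ is flat, with maximal Cohen--Macaulay fibers, over both of its factors.

\begin{prop}\label{P:lift}
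There is a complex $\wt\cP$ on $\cM_X^\chi\times\Jn$ such that $A_L^*\wt\cP\cong\cQ$ and $\iota_*f^*\wt\cP\cong\cT_m|_U$. The transform $\Phi^{\wt\cP}\colon D(\Jn)\to D(\cM_X^\chi)$ takes values in $\cW_m$.
\end{prop}
\begin{proof}
By Proposition \ref{P:comp}, $A_L^*$ is an equivalence from $\cW_m$ onto a localizing subcategory $\cW'$ of $D(X^{[n]})$. For an affine scheme $T'$, a complex on $\cM_X^\chi\times T'$ is the same thing as an $\cO(T')$-module in $D(\cM_X^\chi)$, and likewise for $X^{[n]}$. So $A_L^*$ identifies $\cO(T')$-modules in $\cW_m$ with $\cO(T')$-modules in $\cW'$. Both categories are preserved by base change in $T'$, and the identification commutes with it.

By \eqref{E:QT} and Lemma \ref{L:T}, $f^*\cQ$ is an $\cO(T)$-module in $\cW'$. The same then holds for the pull-back of $\cQ$ to every term of the \v Cech nerve of $f$. These pull-backs lift uniquely and compatibly, and the lifts descend to a complex $\wt\cP$. The isomorphism $\iota_*f^*\wt\cP\cong\cT_m|_U$ is the lift of \eqref{E:QT}.

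Finally, $\Phi^{\wt\cP}$ preserves colimits and sends $f_*D(T)$ into $\cW_m$. So it suffices to see that $f_*D(T)$ generates $D(\Jn)$. By noetherian induction, as in \cite{Nee}, $D(\Jn)$ is generated by sheaves on residual gerbes. The category of sheaves on such a gerbe is semisimple, so each of these sheaves $E$ is a direct summand of $f_*f^*E$.
\end{proof}

We normalize $\wt\cP$ by two line bundles pulled back from the factors:
\[
\Pb=\wt\cP\otimes\Lambda_1\otimes\Lambda_2,\qquad
\Lambda_1=\cD(\cF\otimes L')^{-1}\otimes\cD(\cF),\qquad
\Lambda_2=\cD(L\otimes\cG)^{-1}\otimes\cD(\cG).
\]
The scalars of $\cG$ act with weight $n$ on $\wt\cP$, and with weight $n-\deg_XL=-d$ on $\Pb$.

\begin{proof}[Proof of Theorem A(i)]
The complex $\iota_*f^*\wt\cP\cong\cT_m|_U$ is perfect. By Lemma \ref{L:supp}(i), its derived fiber over each point of $\cM_X^\chi$ is a Cohen--Macaulay sheaf of dimension $m=\dim T$. So $\Pb$ is pseudo-coherent and flat over $\cM_X^\chi$, with maximal Cohen--Macaulay fibers.

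Now restrict to the locus where $G$ is a line bundle, and put $\cP'=\cP\otimes\Lambda_1^{-1}\otimes\Lambda_2^{-1}$. The sequence $0\to A_L^*\cF\to L|_X\to L|_Z\to0$ gives
\[
A_L^*\cP\cong\Nm_Z(\cG)\otimes\Lambda_2,\qquad A_L^*\Lambda_1\cong\Nm_Z(L').
\]
Hence $A_L^*\cP'\cong\Nm_Z(\wt\cG)=\cQ$, by Lemma \ref{L:Q}.

At a point $(F'\oplus F'',\,I_{Z'/X}\otimes L')$ with $\Div F'=Y$, the character of $\cP'$ is $(|Z'\cap Y|,|Z'\cap Y^c|)$. Its two entries have sum $m$, because $Z'$ is a Cartier divisor on $X$. So $\cP'$ is admissible of degree $m$ on affine charts. By the uniqueness of the lifts in the proof of Proposition \ref{P:lift}, we have $\cP'\cong\wt\cP$ on this locus.
\end{proof}

\section{Proof of Theorem A and Corollary B}\label{S:proof}

It remains to prove full faithfulness, and we do so first on the Hilbert scheme. We keep the notation of Section \ref{S:Poin}.

\begin{thm}\label{T:hilb}
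The transform $\Psi\colon D(\Jn)_{-n}\to D(X^{[n]})$ with kernel $\cQ$ is fully faithful.
\end{thm}
\begin{proof}
The scheme $X^{[n]}$ is projective and Gorenstein, and $\cQ$ is flat over $\Jn$. So $\Psi$ has a left adjoint $\Psi^L$. On a perfect complex $E$ it is given by
\begin{equation}\label{E:adj}
\Psi^L(E)=\big(p_{2*}(p_1^*E^\vee\otimes\cQ)\big)^\vee,
\end{equation}
and in general it is the transform with kernel $\mathcal Hom(\cQ,p_1^*\omega_{X^{[n]}})[n]$. The sheaf $\cQ$ is also flat over $X^{[n]}$, with maximal Cohen--Macaulay fibers on the Gorenstein stack $\Jn$, and therefore so is its dual. It follows that $\Psi^L$ preserves bounded coherent complexes.

Fix $G\in\Jn(k)$, and let $\bk(G)$ be the skyscraper sheaf of weight $-n$ at $G$. Then $\Theta=\Psi^L\Psi(\bk(G))$ is a bounded coherent complex. We shall show that $\Theta\cong\bk(G)$.

Choose $Z'\in T$ above $G$. Let $N$ be the component of weight $-n$ of $f_*\iota^*\bk(Z')$, where $\bk(Z')$ is the skyscraper sheaf on the smooth scheme $U$. Since $T$ is Cohen--Macaulay of codimension $m$ in $U$, we have
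\begin{equation}\label{E:N}
\mathcal H^{-i}(N)=\bk(G)^{\oplus\beta_i},\qquad\beta_0=1,\quad\beta_m\ne0,\quad\beta_i=0\text{ for }i\notin[0,m].
\end{equation}

\smallskip
\noindent\underline{Claim 1:} $\Psi^L\Psi(N)\cong(\Sym^nK)^\vee$, where $K=\RHom_S(I_{Z'},\wt\cG)$ is a perfect complex on $\Jn$.

Write $\cT_{j,Z'}$ for the restriction of $\cT_j$ to $\cM_X^\chi\times\{Z'\}$. By \eqref{E:QT} and the projection formula, $\Psi(N)=A_L^*\cT_{m,Z'}$.

Let $E$ be the derived restriction to $X^{[n]}$ of the perfect complex $I_{Z'}^{\{n\}}$ on $S^{[n]}$. By Proposition \ref{P:sym}(i), $E$ is also the restriction of $I_Z^{\{m\}}$ to $X^{[n]}\times\{Z'\}$. On $S\times X^{[n]}$ we have the exact sequence
\[
0\to\cO(-X)\to I_Z\to A_L^*\wt\cF\to0 .
\]
So $E$ has a finite filtration with graded pieces $A_L^*\cT_{j,Z'}$, for $0\le j\le m$.

Let $j<m$. For every $E'\in D(\Jn)_{-n}$, Lemma \ref{L:T} and Propositions \ref{P:comp} and \ref{P:lift} give
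\[
\RHom(A_L^*\cT_{j,Z'},\Psi E')=\RHom(A_L^*\cT_{j,Z'},A_L^*\Phi^{\wt\cP}E')=0 .
\]
So $\Psi^L$ annihilates these pieces, and $\Psi^L\Psi(N)\cong\Psi^L(E)$. By \eqref{E:adj} and \eqref{E:RS}, the latter is dual to $\RHom_{S^{[n]}}(I_{Z'}^{\{n\}},\wt\cG^{\{n\}})=\Sym^nK$.

\smallskip
\noindent\underline{Claim 2:} $(\Sym^nK)^\vee$ is supported at $G$, has cohomology only in degrees $[-m,0]$, and has $\mathcal H^0=\bk(G)$.

Let $G'\in\Jn(k)$, and write $\wt G'=G'\otimes L'^{-1}$ and $\wt G=I_{Z'/X}$. The group $\Ext^2_S(I_{Z'},\wt G')$ is dual to $\Hom(\wt G',I_{Z'}\otimes K_S)=0$. So $K$ has Tor-amplitude $[0,1]$, and its rank is $\chi(\wt G')=1-g-m$.

Every map from $I_{Z'}$ to a pure $\cO_X$-module factors through $\wt G$, because the kernel of $I_{Z'}\otimes\cO_X\to\wt G$ has finite length. So $\Hom(I_{Z'},\wt G')=\Hom(G,G')$. By stability this is $k$ if $G'\cong G$, and $0$ otherwise.

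Away from $G$, the complex $K$ is thus a vector bundle of rank $g+m-1<n$ placed in degree one, and $\Sym^nK=0$.

\'Etale locally near $G$ in $J_X^\natural(q')$, we can write $K=[\cO\xrightarrow{s}\cO^{g+m}]$ with $s(G)=0$. Since $n\ge g+m$, the complex $(\Sym^nK)^\vee$ is the Koszul complex of $s$.

Suppose that $s$ vanishes on a local Artin subscheme $\Spec R$. Then $I_{Z'}\to\wt G$ lifts to a map $\wt G\otimes R\to\wt\cG_R$. This is an isomorphism, by flatness and Nakayama's lemma, so the family over $R$ is trivial. Hence the $g+m$ components of $s$ generate the maximal ideal of the local ring at $G$. This ring is Cohen--Macaulay of dimension $g$, by Theorem C(i). So the Koszul homology vanishes above degree $m$ and equals $k$ in degree zero. This proves Claim 2.

\smallskip
Take any closed point at which the stalk of $\Theta$ is non-zero. Let $a$ and $b$ be the lowest and the highest degree in which that stalk has cohomology. By \eqref{E:N}, at this point
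\[
\mathcal H^b(\Psi^L\Psi N)=\mathcal H^b(\Theta),\qquad\mathcal H^{a-m}(\Psi^L\Psi N)=\mathcal H^a(\Theta)^{\oplus\beta_m}.
\]
By the two claims, the point is $G$, we have $b\le0\le a$, and $\Theta\cong\bk(G)$. The counit $\Theta\to\bk(G)$ is adjoint to the identity of the non-zero object $\Psi(\bk(G))$. So it is non-zero, and therefore an isomorphism.

The counit $\Psi^L\Psi\to\mathrm{id}$ is induced by a morphism of kernels on $\Jn\times\Jn$ \cite{BFN}. Both kernels are pseudo-coherent, since $X^{[n]}$ is proper. We have shown that the cone has zero derived restriction to $\{G\}\times\Jn$ for every closed point $G$. By Nakayama's lemma the cone vanishes, so $\Psi$ is fully faithful.
\end{proof}

\begin{proof}[Proof of Theorem A(ii)]
By base change, $\Psi=A_L^*\circ\Phi^{\wt\cP}$. The functor $\Phi^{\wt\cP}$ takes values in $\cW_m$, by Proposition \ref{P:lift}, and $A_L^*$ is fully faithful on $\cW_m$. So Theorem \ref{T:hilb} shows that $\Phi^{\wt\cP}\colon D(\Jn)_{-n}\to D(\cM_X^\chi)$ is fully faithful. By Proposition \ref{P:comp}, it remains so after restriction to any $\Jb_X(q)$. Passing from $\wt\cP$ to $\Pb$ only composes the functor with tensor products by line bundles.
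\end{proof}

\begin{proof}[Proof of Corollary B]
The first formula holds because $\Pb_G=\Phi^{\Pb}(\bk(G))$. Suppose that $X$ is numerically connected. Then $\cO_X$ lies in $\Jn_X(q^{\rm can})$ by Remark \ref{R:conn}, and $\Pb_{\cO_X}$ is trivial by Theorem A(i). The point $\cO_X$ is a smooth point of $J_X^\natural(q^{\rm can})$ with tangent space $H^1(X,\cO_X)$. The second assertion now follows from the first and the Koszul resolution.
\end{proof}

\section{Appendix: fibers of the Hitchin fibration}

Let $C$ be a smooth projective curve of genus $g_C$, let $N$ be a line bundle of positive degree on $C$, and let $S$ be the projective completion of the total space of $N$. Let $X\subset S$ be any spectral curve of degree $r$. Every subcurve $Y$ is a spectral curve of some degree $r_Y$, and
\[
\delta_Y=r_Y(r-r_Y)\deg N,\qquad K_S\cdot Y=r_Y(2g_C-2-\deg N).
\]
So $X$ is numerically connected.

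Under the spectral correspondence, $\Div F$ is cut out by the characteristic polynomial. Hence the truncation of $\cM_X$ is the fiber over $X$ of the Hitchin morphism for $N$-twisted Higgs pairs. The generalized line bundles correspond to the generically regular Higgs fields.

Theorem A therefore applies over every point of the Hitchin base, including the origin, and for any two degrees, coprime to $r$ or not. It embeds the twisted derived category of the stable, generically regular pairs of one degree into the derived category of the semistable pairs of the other. By Theorem C, no derived structure intervenes when $\deg N\ge2g_C-2$.

\begin{thebibliography}{MRV2}

\bibitem[AHLH]{AHLH} J. Alper, D. Halpern-Leistner, J. Heinloth, \emph{Existence of moduli spaces for algebraic stacks}, Invent. Math. 234 (2023).

\bibitem[AK]{AK79} A. Altman, S. Kleiman, \emph{Bertini theorems for hypersurface sections containing a subscheme}, Comm. Algebra 7 (1979).

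\bibitem[Ar1]{Ar1} D. Arinkin, \emph{Cohomology of line bundles on compactified Jacobians}, Math. Res. Lett. 18 (2011).

\bibitem[Ar2]{Ar2} D. Arinkin, \emph{Autoduality of compactified Jacobians for curves with plane singularities}, J. Algebraic Geom. 22 (2013).

\bibitem[AF]{AF} D. Arinkin, R. Fedorov, \emph{Partial Fourier--Mukai transform for integrable systems with applications to Hitchin fibration}, Duke Math. J. 165 (2016).

\bibitem[BFN]{BFN} D. Ben-Zvi, J. Francis, D. Nadler, \emph{Integral transforms and Drinfeld centers in derived algebraic geometry}, J. Amer. Math. Soc. 23 (2010).

\bibitem[Bri]{Bri} J. Brian\c con, \emph{Description de $\mathrm{Hilb}^n\mathbb C\{x,y\}$}, Invent. Math. 41 (1977).

\bibitem[BKR]{BKR} T. Bridgeland, A. King, M. Reid, \emph{The McKay correspondence as an equivalence of derived categories}, J. Amer. Math. Soc. 14 (2001).

\bibitem[DP]{DP} R. Donagi, T. Pantev, \emph{Langlands duality for Hitchin systems}, Invent. Math. 189 (2012).

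\bibitem[Hai]{Hai} M. Haiman, \emph{Hilbert schemes, polygraphs and the Macdonald positivity conjecture}, J. Amer. Math. Soc. 14 (2001).

\bibitem[HL]{HL} D. Halpern-Leistner, \emph{Derived $\Theta$-stratifications and the $D$-equivalence conjecture}, arXiv:2010.01127.

\bibitem[HuL]{HuL} D. Huybrechts, M. Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge Univ. Press, 2010.

\bibitem[Kas]{Kas} J. L. Kass, \emph{Autoduality holds for a degenerating abelian variety}, arXiv:1507.07963.

\bibitem[KM]{KM} F. Knudsen, D. Mumford, \emph{The projectivity of the moduli space of stable curves I}, Math. Scand. 39 (1976).

\bibitem[Kru]{Kru} A. Krug, \emph{Remarks on the derived McKay correspondence for Hilbert schemes of points and tautological bundles}, Math. Ann. 371 (2018).

\bibitem[Li]{Li} M. Li, \emph{Construction of the Poincar\'e sheaf for higher genus curves}, preprint, 2018.

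\bibitem[Lys]{Lys} S. Lysenko, \emph{Local geometrized Rankin--Selberg method for $\mathrm{GL}(n)$}, Duke Math. J. 111 (2002).

\bibitem[MRV1]{MRV1} M. Melo, A. Rapagnetta, F. Viviani, \emph{Fourier--Mukai and autoduality for compactified Jacobians. I}, J. Reine Angew. Math. 755 (2019); arXiv:1207.7233.

\bibitem[MRV2]{MRV2} M. Melo, A. Rapagnetta, F. Viviani, \emph{Fourier--Mukai and autoduality for compactified Jacobians. II}, Geom. Topol. 23 (2019); arXiv:1308.0564.

\bibitem[Muk]{Muk} S. Mukai, \emph{Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves}, Nagoya Math. J. 81 (1981).

\bibitem[Nee]{Nee} A. Neeman, \emph{The chromatic tower for $D(R)$}, Topology 31 (1992).

\bibitem[PaT]{PaT} T. P\u adurariu, Y. Toda, \emph{The Dolbeault geometric Langlands conjecture via limit categories}, preprint, 2025.

\bibitem[PT]{PT} R. Pandharipande, R. P. Thomas, \emph{Stable pairs and BPS invariants}, J. Amer. Math. Soc. 23 (2010).

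\bibitem[Qui]{Qui} D. Quillen, \emph{On the (co-)homology of commutative rings}, Proc. Sympos. Pure Math. 17 (1970).

\bibitem[Sim]{Sim} C. Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety I}, Publ. Math. IH\'ES 79 (1994).

\bibitem[Tel]{Tel} C. Teleman, \emph{The quantization conjecture revisited}, Ann. of Math. 152 (2000).

\bibitem[To1]{To1} Y. Toda, \emph{A proof of Dolbeault geometric Langlands for $\mathrm{GL}_2$ with reduced spectral curves}, arXiv:2602.09359.

\bibitem[To2]{To2} Y. Toda, \emph{The Dolbeault geometric Langlands correspondence for type $A$ groups beyond the elliptic locus}, arXiv:2606.28878.

\bibitem[TV]{TV} B. To\"en, M. Vaqui\'e, \emph{Moduli of objects in dg-categories}, Ann. Sci. \'Ecole Norm. Sup. 40 (2007).

\bibitem[Yua]{Yua} Y. Yuan, \emph{Sheaves on non-reduced curves in a projective surface}, Sci. China Math. 66 (2023).

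\end{thebibliography}

\end{document}
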